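\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[On the localization length for the Anderson model on a strip]{On quasi-polynomial and linear bounds for the localization length of the Anderson model on a strip}
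\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the localization length of the Anderson model on a strip of width $W$ is at most $\exp(C\log^2W)$, at every energy and every fixed disorder strength. The earlier bounds were at least exponential in $W$. The potentials are required to have a bounded density, with mild decay, that is bounded below on some interval. When they have a Cauchy component, we show that the $k$-th smallest non-negative Lyapunov exponent is at least $ck/W$, which for $k=1$ is the conjectured bound. Both estimates are uniform over all real symmetric operators in the vertical direction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Z_W=\Z\times\{1,\ldots,W\}$, and let $H$ act on $l^2(\Z,\CC^W)$ by
\begin{equation*}
(H\psi)_n=-\psi_{n-1}-\psi_{n+1}+\big(S+\diag(V_{(n,1)},\ldots,V_{(n,W)})\big)\psi_n.
\end{equation*}
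Here $S$ is any real symmetric matrix; the Anderson model corresponds to the discrete Laplacian on a path or a cycle. The potentials $V_i$, $i\in\Z_W$, are i.i.d.\ with density $v$. For our first theorem we suppose that
\begin{equation}\label{eq:upper}
v\le A_0,\qquad \pr{|V_i|\ge T}\le A_1/T\quad(T\ge1),
\end{equation}
and that there is a bounded open interval $I\ne\emptyset$ such that
\begin{equation}\label{eq:lower}
v\ge A_2>0\quad\text{on } I.
\end{equation}
All uniform, Gaussian and Cauchy laws satisfy these conditions.

The localization length of $H$ is expected to grow at most like a power of $W$. Binder, Goldstein and Voda \cite{BGV15} bounded it by $\exp(CW^2)$, assuming \eqref{eq:upper} and $v\ge e^{-BW}$ on a long interval exponentially far from the origin. Bourgain \cite{Bou13} obtained $\exp(CW(\log W)^4)$ for the Anderson model with a bounded density. As far as we know the exponential dependence on $W$ has not been removed since; see the discussion in \cite{Dro25}. The conjecture that the lowest non-negative Lyapunov exponent is at least $c/W$ is recorded in \cite{BGV14}, where the sum of the exponents is estimated. It agrees with the perturbation theory of Schulz-Baldes \cite{SB04}, in which the disorder is small depending on $W$. Polynomial bounds, by now sharp, are available when whole $W\times W$ blocks are random \cite{Sch09,CS22,CPSS24,Dro25,Dro26,Yin26}. Finally, the preprint \cite{OAI26} announces pure point spectrum on $\Z^2$ for uniform potentials, without asserting exponential decay. We use none of its results.

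We fix some notation. For $J\subset\Z$ put $J_W=J\times\{1,\ldots,W\}$. Let $H_{[a,b]}$ be the Dirichlet restriction of $H$ to $[a,b]_W$, and for $E\in\R$ let $G^E_{[a,b]}(n,m)$ be the $W\times W$ block of $(H_{[a,b]}-E)^{-1}$ indexed by the columns $\{n\}_W$ and $\{m\}_W$ of the strip. Singular values are denoted by $s_1\ge s_2\ge\cdots$. The transfer matrix $\mc T_L$ maps $(\psi_1,\psi_0)$ to $(\psi_{L+1},\psi_L)$ whenever $H\psi=E\psi$. The non-negative Lyapunov exponents are
\begin{equation*}
\gamma_k^E=\lim_{L\to\infty}L^{-1}\,\E\log s_k(\mc T_L),\qquad k=1,\ldots,W.
\end{equation*}

Our main result, proved in section \ref{sec:decay}, bounds the localization length by $\exp(C\log^2W)$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:upper} and \eqref{eq:lower}. There is a constant $C_0=C_0(A_0,A_1,A_2,I)$ such that for all $W\ge2$, all real symmetric $S$, all $E\in\R$ and all $n,m\in[a,b]$,
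\begin{equation*}
\E\norm{G^E_{[a,b]}(n,m)}^{1/4}\le C_0W\exp(-|n-m|/L_W),\qquad L_W=\exp(C_0\log^2W).
\end{equation*}
\end{theorem}

\begin{remark}
By Markov's inequality,
\begin{equation*}
\pr{\log\norm{G^E_{[a-L,a+L]}(a,a\pm L)}\le-L/L_W\text{ for both signs}}\ge1-2C_0We^{-3L/(4L_W)}.
\end{equation*}
This is the estimate of \cite[Theorem 1.2]{BGV15} with $\log^2W$ in place of $W^2$, and with an exceptional probability that is exponentially small in $L$. Jensen's inequality and \eqref{eq:transfer} give $\gamma_W^E\ge\exp(-C_0\log^2W)$.
\end{remark}

For a smaller class of potentials, which contains the Lloyd model \cite{Llo69}, we reach the conjectured order $1/W$. The proof is given in section \ref{sec:cauchy} and is independent of that of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:cauchy}
Let $V_i=V_i^0+\lambda\xi_i$, where $0<\lambda\le1$, the $\xi_i$ are i.i.d.\ standard Cauchy variables, and the $V_i^0$ are i.i.d., independent of $(\xi_i)$, with $\E\log(1+|V^0_i|)<\infty$. Then for all real symmetric $S$, all $E\in\R$, $L\ge1$ and $1\le k\le W$,
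\begin{equation*}
\E\log s_k\big(G^E_{[1,L]}(1,L)\big)\le-\frac{\lambda^2k}{16W}L+\log\frac{220W^2}{\lambda^3},
\qquad\text{and}\qquad
\gamma^E_{W+1-k}\ge\frac{\lambda^2k}{16W}.
\end{equation*}
\end{theorem}

These results have three limitations. First, Theorem \ref{thm:main} stops short of the expected power law. Second, both proofs use that $S$ is real, whereas \cite{BGV15} allows complex Hermitian $S$. Third, \eqref{eq:lower} is not needed in \cite{Bou13}. It does hold for any fixed density that meets the hypothesis of \cite{BGV15} for even one value of $W$.

Here is an informal account of the proof of Theorem \ref{thm:main}. Let $G(z)$ be the resolvent of a real symmetric $N\times N$ matrix with random diagonal, let $X$ be a position operator, and put $K(z)=[X,G(z)]$. The Hilbert--Schmidt norm $\norm{K(z)}_2$ measures how far a wave travels in time $1/\eta$, where $\eta=\Im z$. A finite speed of propagation gives the ballistic bound $\E\norm{K(z)}_2^2\lesssim N\eta^{-3}$. On a strip it is enough to beat this bound by a large power of $W$.

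If nothing is gained between two scales $\eta_0\gg\eta$, then $K=K(z_0)$ almost commutes with $G(z)$. However, $K$ is antisymmetric and $G(z)$ is symmetric. The main part of the derivative of $[G(z),K]$ in one potential is therefore a symmetrized tensor $(Kg)g^T+g(Kg)^T$, where $g$ is a column of $G(z)$, and its two terms cannot cancel. An integration by parts converts this into a lower bound for the commutator, with an absolute constant. We thus gain a fixed factor each time $\eta$ is divided by a suitable power of $W$, and $O(\log W)$ steps are enough.

Deducing localization from a lower bound on fluctuations is the strategy of \cite{Sch09,BGV15}, where the fluctuating quantity is the logarithm of the Green's function. The quantity $\eta^2\norm{K(z)}_2^2$ is, up to normalization, the Kubo conductivity, and it is also a case of the scattering energy used in \cite{OAI26}.

The argument just sketched does not involve the strip. It yields the following theorem, proved in section \ref{sec:comm}. We write $\langle f,g\rangle=f^*g$.

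\begin{theorem}\label{thm:abstract}
Let $w=\varphi^2$ be a probability density, with $\varphi\in C_c^\infty(\R)$ real. Let $h=h_0+\diag(U_x)$, where $h_0$ is a deterministic real symmetric matrix of size at most $N$ and the $U_x$ are i.i.d.\ with density $w$. Let $X=\diag(X_x)$ be deterministic and real. Suppose that for some constant $B>0$, almost surely,
\begin{equation}\label{eq:speed}
|\langle f,[h,X]f\rangle|\le B\big(\norm f^2+\norm{hf}^2\big)\quad\text{for all complex vectors } f.
\end{equation}
Then, with $c_0=1/4000$ and $C=C(w)$, we have for all $x,y$
\begin{equation*}
\pr{|X_x-X_y|\,|h^{-1}(x,y)|\ge BNe^{-c_0\sqrt{\log N}}}\le Ce^{-c_0\sqrt{\log N}}.
\end{equation*}
\end{theorem}

\section{Lower bound for the fluctuations of a commutator}\label{sec:comm}

This section contains the proof of Theorem \ref{thm:abstract}, whose hypotheses are in force throughout. The central step is Proposition \ref{prop:comm}. The constants $C$, and those implied by $\lesssim$, depend only on $w$. We let $e_x$ be the coordinate vectors and $\partial_x=\partial/\partial U_x$, and we put
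\begin{equation*}
G(z)=(h-z)^{-1},\qquad K(z)=[X,G(z)]=G(z)[h,X]G(z).
\end{equation*}
Since $h$ is real symmetric, $G(z)^T=G(z)$ and $K(z)^T=-K(z)$. By the first resolvent identity,
\begin{equation}\label{eq:two-points}
K(z)=(1+\zeta G(z))K(z_0)(1+\zeta G(z)),\qquad\zeta=z-z_0,
\end{equation}
for $z,z_0\notin\spec h$. We begin with two elementary lemmas.

\begin{lemma}\label{lem:basic}
Let $z=t+i\eta$ with $\eta>0$.
\begin{enumerate}[(i)]
\item $\E\,\eta\norm{G(z)e_x}^2\le\pi\norm w_\infty$, and $\pr{\dist(t,\spec h)\le\eta}\le2\pi\norm w_\infty N\eta$.
\item If $|z|\le1$, then for all vectors $f,f'$
\begin{gather}
|f'^TK(z)f|\le B(\norm{f'}+2\norm{G(z)f'})(\norm f+2\norm{G(z)f}),\label{eq:K-form}\\
\norm{K(z)f}\le3B\eta^{-1}(\norm f+2\norm{G(z)f}).\label{eq:K-norm}
\end{gather}
In particular $\E\norm{K(z)e_x}^2\lesssim B^2\eta^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\eta\norm{G(z)e_x}^2=\Im G(z)_{xx}=\Im(U_x-\Sigma)^{-1}$, where $\Sigma$ is independent of $U_x$ and $\Im\Sigma>0$. Integrating in $U_x$ gives the first bound. The second follows because $\dist(t,\spec h)\le\eta$ implies $2\eta\tr\Im G(z)\ge1$.

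(ii) By \eqref{eq:speed}, the Hermitian matrix $i(1+h^2)^{-1/2}[h,X](1+h^2)^{-1/2}$ has norm at most $B$. Moreover
\begin{equation*}
\norm{(1+h^2)^{1/2}G(z)f}=\norm{f+(z-i)G(z)f}\le\norm f+2\norm{G(z)f}\le3\eta^{-1}\norm f.
\end{equation*}
This gives \eqref{eq:K-form} and \eqref{eq:K-norm}. The last claim follows from (i).
\end{proof}

Let $\sigma_x=w'(U_x)/w(U_x)$. These variables are independent and centered, and $\E\sigma_x^2=4\int\varphi'^2\lesssim1$. The next lemma is the usual $L^2$ computation for a divergence; compare \cite[Section 1.3]{Nua06} for the Gaussian case.

\begin{lemma}\label{lem:parts}
Let $R$ and $Y_x$ be smooth functions of $U=(U_x)$ with values in a finite-dimensional real Hilbert space with inner product $(\cdot,\cdot)$. Then
\begin{equation*}
\E\sum_x(Y_x,\partial_xR)\le50\,\E\norm R^2+\frac1{100}\E\Big(\sum_{x,y}\norm{\partial_yY_x}\,\norm{\partial_xY_y}+\sum_x\sigma_x^2\norm{Y_x}^2\Big).
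\end{equation*}
\end{lemma}

\begin{proof}
Let $D_x=\partial_x+\sigma_x$, so that $\E(D_xf,g)=-\E(f,\partial_xg)$, and let $Z=\sum_xD_xY_x$. The left side equals $-\E(Z,R)\le50\,\E\norm R^2+\frac1{200}\E\norm Z^2$. For $x\ne y$ the operators $\partial_x$ and $D_y$ commute, so two integrations by parts give
\begin{equation*}
\E(D_xY_x,D_yY_y)=\E(\partial_yY_x,\partial_xY_y).
\end{equation*}
For $x=y$ we use $\norm{D_xY_x}^2\le2\norm{\partial_xY_x}^2+2\sigma_x^2\norm{Y_x}^2$.
\end{proof}

\begin{proposition}\label{prop:comm}
Let $0<\eta_0\le\delta\le1/64$, let $z_0=t_0+i\eta_0$ satisfy $|z_0|\le1$, and put $\eta=\delta^2\eta_0$. Then
\begin{equation*}
\frac\eta\pi\,\E\int_\R\norm{[G(t+i\eta),K(z_0)]}_2^2\,dt\ge\frac1{200}\E\norm{K(z_0)}_2^2-C\delta B^2N\eta_0^{-3}.
\end{equation*}
\end{proposition}

\begin{proof}
Write $z=t+i\eta$, $G=G(z)$, $G^0=G(z_0)$, $K=K(z_0)$, $\beta=B^2\eta_0^{-3}$ and $d\mu=\pi^{-1}\eta\,dt$. The spectral theorem gives $\int G^*G\,d\mu=1$. Hence, for any matrix $A$ and vector $f$ that do not depend on $t$,
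\begin{equation}\label{eq:planch}
\int\norm{AG}_2^2\,d\mu=\int\norm{GA}_2^2\,d\mu=\norm A_2^2,\qquad\int\norm{Gf}^2\,d\mu=\norm f^2.
\end{equation}
Define
\begin{gather*}
g_x=Ge_x,\qquad g_x^0=G^0e_x,\qquad\rho_x=\eta\norm{g_x}^2,\qquad\rho_x^0=\eta_0\norm{g^0_x}^2,\\
\tau_x=1+\rho_x^0,\qquad\omega_x=\rho_x+\delta\tau_x.
\end{gather*}
Note that $\tau_x$ does not depend on $t$, that $\E\tau_x\lesssim1$, and that
\begin{equation}\label{eq:ward}
\eta\sum_y|G_{xy}|^2=\rho_x\le\omega_x,\qquad\eta\sum_y|G^0_{xy}|^2=\delta^2\rho_x^0\le\delta\omega_x.
\end{equation}
For each $t$ we will apply Lemma \ref{lem:parts} in the space of complex matrices, with $(A,A')=\Re\tr A^*A'$, to
\begin{equation*}
R=[G,K],\qquad Y_x=\frac\eta{\omega_x}(Kg_x)g_x^T.
\end{equation*}

We need two preliminary bounds. By \eqref{eq:ward},
\begin{equation}\label{eq:Y}
\norm{Y_x}_2^2\le\frac\eta{\omega_x}\norm{Kg_x}^2\le\frac\eta{\delta\tau_x}\norm{Kg_x}^2.
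\end{equation}
Next, $\partial_yG^0=-g_y^0(g_y^0)^T$ and $(X-X_y)g^0_y=Ke_y$, so $\partial_yK=g_y^0(Ke_y)^T-(Ke_y)(g_y^0)^T$. Thus $\norm{\partial_yK}_2^2\le4\eta_0^{-1}\tau_y\norm{Ke_y}^2$, and therefore
\begin{equation}\label{eq:dK}
\sum_y\frac\eta{\delta\tau_y}\norm{\partial_yK}_2^2\le4\delta\norm K_2^2.
\end{equation}

We first estimate the left side in Lemma \ref{lem:parts}. Since $\partial_xG=-g_xg_x^T$ and $K^T=-K$,
\begin{equation*}
\partial_xR=(Kg_x)g_x^T+g_x(Kg_x)^T+[G,\partial_xK].
\end{equation*}
For any vectors $f,g$ one has $(fg^T,fg^T+gf^T)=\norm f^2\norm g^2+|\langle f,g\rangle|^2$. It follows that
\begin{equation}\label{eq:pointwise}
(Y_x,\partial_xR)\ge\norm{Kg_x}^2-\frac{\delta\tau_x}{\omega_x}\norm{Kg_x}^2-\norm{Y_x}_2\norm{[G,\partial_xK]}_2.
\end{equation}
We sum over $x$ and integrate against $\mu$. By \eqref{eq:planch} the first term gives $\norm K_2^2$. By \eqref{eq:Y}, Cauchy--Schwarz, \eqref{eq:planch} and \eqref{eq:dK}, the third term contributes at most
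\begin{equation*}
\norm K_2\Big(\sum_x\frac\eta{\delta\tau_x}\cdot4\norm{\partial_xK}_2^2\Big)^{1/2}\le4\sqrt\delta\,\norm K_2^2\le\frac12\norm K_2^2.
\end{equation*}
For the second term we use \eqref{eq:K-norm} in the form
\begin{equation}\label{eq:Kg}
\norm{Kg_x}^2\lesssim B^2\eta_0^{-2}\big(\norm{g_x}^2+\norm{G^0g_x}^2\big).
\end{equation}
As $G^0g_x=(g_x-g_x^0)/(z-z_0)$, \eqref{eq:ward} gives $\eta\norm{G^0g_x}^2\le4\omega_x|z-z_0|^{-2}$. Also $\int|z-z_0|^{-2}dt\le2\pi/\eta_0$ and $\delta\tau_x\le\omega_x$. Hence
\begin{equation*}
\int\frac{\delta\tau_x}{\omega_x}\norm{Kg_x}^2\,d\mu\lesssim B^2\eta_0^{-2}\big(1+\delta\tau_x\eta_0^{-1}\big)\lesssim\delta\beta\tau_x,
\end{equation*}
where we used $\eta_0\le\delta$. Taking expectations, we conclude from \eqref{eq:pointwise} that
\begin{equation}\label{eq:left}
\E\int\sum_x(Y_x,\partial_xR)\,d\mu\ge\frac12\E\norm K_2^2-C\delta\beta N.
\end{equation}

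We turn to the derivatives of $Y_x$. From $\partial_yg_x=-G_{xy}g_y$ we get $|\partial_y\rho_x|\le2|G_{xy}|(\rho_x\rho_y)^{1/2}$, and the analogous bound holds for $\rho_x^0$. So
\begin{equation*}
|\partial_y\omega_x|\le2\big(|G_{xy}|+|G^0_{xy}|\big)(\omega_x\omega_y)^{1/2}.
\end{equation*}
By the product rule,
\begin{equation*}
\partial_yY_x=\frac\eta{\omega_x}\Big(-\frac{\partial_y\omega_x}{\omega_x}Kg_xg_x^T-G_{xy}Kg_xg_y^T-G_{xy}Kg_yg_x^T+(\partial_yK)g_xg_x^T\Big).
\end{equation*}
Put $a_{xy}=(\omega_x/\omega_y)^{1/2}\norm{\partial_yY_x}_2$. Using $\norm{g_x}\le(\omega_x/\eta)^{1/2}$ we obtain
\begin{equation*}
a_{xy}\le\sqrt{\frac\eta{\omega_x}}\big(3|G_{xy}|+2|G^0_{xy}|\big)\norm{Kg_x}+\sqrt{\frac\eta{\omega_y}}\,|G_{xy}|\,\norm{Kg_y}+\sqrt{\frac\eta{\delta\tau_y}}\,\norm{(\partial_yK)g_x}.
\end{equation*}
Minkowski's inequality, together with \eqref{eq:planch}, \eqref{eq:ward} and \eqref{eq:dK}, yields
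\begin{equation*}
\Big(\int\sum_{x,y}a_{xy}^2\,d\mu\Big)^{1/2}\le\big(3+2\sqrt\delta+1+2\sqrt\delta\big)\norm K_2\le5\norm K_2.
\end{equation*}
The weights cancel in the product $a_{xy}a_{yx}$, and so
\begin{equation}\label{eq:right}
\int\sum_{x,y}\norm{\partial_yY_x}_2\norm{\partial_xY_y}_2\,d\mu=\int\sum_{x,y}a_{xy}a_{yx}\,d\mu\le25\norm K_2^2.
\end{equation}

Finally, $G^0g_x=Gg_x^0$, so \eqref{eq:Kg} and \eqref{eq:planch} give $\int\norm{Kg_x}^2d\mu\lesssim\beta\tau_x$. By \eqref{eq:Y} we then have $\int\norm{Y_x}_2^2\,d\mu\lesssim\beta\eta/\delta\le\delta\beta$ almost surely. Therefore
\begin{equation}\label{eq:fisher}
\E\int\sum_x\sigma_x^2\norm{Y_x}_2^2\,d\mu\lesssim\delta\beta N.
\end{equation}
We integrate the inequality of Lemma \ref{lem:parts} against $\mu$ and insert \eqref{eq:left}, \eqref{eq:right} and \eqref{eq:fisher}. The result is
\begin{equation*}
\frac12\E\norm K_2^2\le50\,\E\int\norm R_2^2\,d\mu+\frac14\E\norm K_2^2+C\delta\beta N,
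\end{equation*}
which is the assertion.
\end{proof}

We measure the gain over the ballistic bound by
\begin{equation*}
u(z)=\frac{(\Im z)^3}{B^2N}\,\E\norm{K(z)}_2^2.
\end{equation*}
Lemma \ref{lem:basic} shows that $u(z)\lesssim1$ for $|z|\le1$.

\begin{proposition}\label{prop:step}
Under the assumptions of Proposition \ref{prop:comm}, there is a deterministic $t\in\R$ with $|t-t_0|\le10\eta_0$ such that
\begin{equation*}
u(t+i\eta)\le(1-10^{-3})u(z_0)+C\delta.
\end{equation*}
\end{proposition}

\begin{proof}
We keep the notation $z,G,K,\beta,\mu$ from the previous proof. Let $E_j$ be the eigenvalues of $h$, and let $K_{jk}$ be the entries of $K$ in an orthonormal eigenbasis. The formula
\begin{equation*}
\int_\R\frac{dt}{|E_j-z|^2|E_k-z|^2}=\frac{2\pi}{\eta\,((E_j-E_k)^2+4\eta^2)}
\end{equation*}
shows that
\begin{equation*}
2\eta^2\int\norm{GKG}_2^2\,d\mu=\sum_{j,k}\frac{4\eta^2|K_{jk}|^2}{(E_j-E_k)^2+4\eta^2}=\norm K_2^2-\frac12\int\norm{[G,K]}_2^2\,d\mu.
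\end{equation*}
Let $\zeta=z-z_0$ and $d=\eta_0-\eta$, so that $|\zeta|^2=(t-t_0)^2+d^2$. By \eqref{eq:two-points},
\begin{equation*}
\zeta^{-2}K(z)=GKG+\zeta^{-1}(GK+KG)+\zeta^{-2}K.
\end{equation*}
In the norm $(2\eta^2\int\norm\cdot_2^2\,d\mu)^{1/2}$ the last two terms are at most $2\sqrt2(\eta/d)\norm K_2$ and $(\eta/d)^{3/2}\norm K_2$, respectively. Since $\eta/d\le2\delta^2$ and $\E\norm K_2^2\lesssim\beta N$, Proposition \ref{prop:comm} gives
\begin{equation*}
\frac{2\eta^3}\pi\int_\R\frac{\E\norm{K(z)}_2^2}{|\zeta|^4}\,dt\le\Big(1-\frac1{400}\Big)\E\norm K_2^2+C\delta\beta N.
\end{equation*}
Now $d\nu=2\pi^{-1}d^3|\zeta|^{-4}dt$ is a probability measure and $d\le\eta_0$. Hence
\begin{equation*}
\int u(t+i\eta)\,d\nu(t)\le\Big(1-\frac1{400}\Big)u(z_0)+C\delta.
\end{equation*}
It remains to note that $\nu(|t-t_0|\le10\eta_0)\ge1-10^{-3}$ and $1-\frac1{400}\le(1-10^{-3})^2$.
\end{proof}

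\begin{proof}[Proof of Theorem \ref{thm:abstract}]
We may assume that $N$ exceeds a large absolute constant. Set
\begin{equation*}
\theta=\exp(-10^{-3}\sqrt{\log N}),\quad\delta=\theta^{11},\quad n=\lceil10^3\log(1/\delta)\rceil,\quad\eta=\frac\theta N,\quad\eta_1=\frac1{\theta^3N}.
\end{equation*}
Then $\delta^{-2n}\le\exp(2002\log^2\delta)\le N^{1/4}$, so $\delta^{-2n}\eta\le N^{-3/4}\le\delta$. We apply Proposition \ref{prop:step} $n$ times, starting from the point $i\delta^{-2n}\eta$. All the points obtained lie in the unit disk, and the last one, $z=t+i\eta$, satisfies
\begin{equation}\label{eq:gain}
|t|\le11N^{-3/4},\qquad\E\norm{K(z)}_2^2\lesssim\delta B^2N\eta^{-3}.
\end{equation}

Next we pass to a single entry of $K(t)$. Let $\Omega$ be the event $\dist(t,\spec h)>\eta$. Its complement has probability $\lesssim\theta$ by Lemma \ref{lem:basic}. On $\Omega$ we have $\norm{(h-z)G(t)}\le\sqrt2$, whence
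\begin{equation*}
\norm{G(t)f}\le\sqrt2\norm{G(z)f},\qquad\norm{K(t)}\le2\norm{K(z)}_2.
\end{equation*}
Let $G_1=G(t+i\eta_1)$ and $K_1=K(t+i\eta_1)$. From \eqref{eq:two-points} and $G(t)K_1G(t)=G_1K(t)G_1$ we get
\begin{equation*}
K(t)=K_1-i\eta_1\big(G(t)K_1+K_1G(t)\big)-\eta_1^2G_1K(t)G_1.
\end{equation*}
Consequently, on $\Omega$,
\begin{multline*}
|K(t)_{xy}|\lesssim|(K_1)_{xy}|+\eta_1\norm{G(z)e_x}\norm{K_1e_y}+\eta_1\norm{K_1e_x}\norm{G(z)e_y}\\
+\eta_1^2\norm{G_1e_x}\norm{G_1e_y}\norm{K(z)}_2.
\end{multline*}
We bound the first term by \eqref{eq:K-form}. Each term is then a product of at most three random factors, whose second moments are controlled by Lemma \ref{lem:basic} and \eqref{eq:gain}. H\"older's inequality gives
\begin{equation*}
\big(\E\,1_\Omega|K(t)_{xy}|^{1/2}\big)^2\lesssim\frac B{\eta_1}+\frac B{\sqrt{\eta\eta_1}}+\frac{B\eta_1\sqrt{\delta N}}{\eta^{3/2}}\lesssim\theta BN.
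\end{equation*}
Since $K(t)_{xy}=(X_x-X_y)(h-t)^{-1}(x,y)$, Markov's inequality yields
\begin{equation}\label{eq:at-t}
\pr{|X_x-X_y|\,|(h-t)^{-1}(x,y)|\ge\theta^{1/2}BN}\lesssim\theta^{1/4}.
\end{equation}

It remains to remove $t$. The matrix $h-t$ is obtained from $h$ by replacing each $U_x$ with $U_x-t$. The derivative in $s$ of the density $\prod_xw(u_x+s)$ has $L^1$ norm $\E|\sum_x\sigma_x|\lesssim\sqrt N$. So the laws of $h$ and $h-t$ differ in total variation by at most $C|t|\sqrt N\lesssim N^{-1/4}$, and \eqref{eq:at-t} also holds with $t=0$. As $\theta^{1/2}\le\theta^{1/4}=e^{-c_0\sqrt{\log N}}$, the theorem follows.
\end{proof}

\section{Analysis of the Schur complement on a random set of sites}\label{sec:schur}

The density $v$ need not be smooth, so Theorem \ref{thm:abstract} does not apply to $H_{[1,L]}-E$ itself. We will apply it to the Schur complement on a random set of sites where the potential has a smooth conditional law. The purpose of this section is to verify \eqref{eq:speed} for that matrix. Here and in section \ref{sec:decay}, constants depend only on $A_0,A_1,A_2,I$.

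Fix a density $w$ as in Theorem \ref{thm:abstract}, supported in $I$, and $p\in(0,1/2]$ such that $pw\le A_2$. Then $v'=(v-pw)/(1-p)$ is a probability density and $v'\le2v$. Take three independent objects: i.i.d.\ variables $U_i$ with density $w$, i.i.d.\ variables $V_i'$ with density $v'$, and a set $\mc A\subset\Z_W$ that contains each site independently with probability $p$. We may realize the potential as
\begin{equation*}
V_i=U_i\quad(i\in\mc A),\qquad V_i=V_i'\quad(i\notin\mc A).
\end{equation*}
Let $H'$ be the operator with potential $V'$ at all sites. It is independent of $\mc A$.

Let $\ell=2\lceil C_1W^2\rceil$ and $T=C_2\ell W$, where $C_1$ and $C_2$ are large; in particular $T\ge1$ and $I\subset[-T,T]$. For $\zeta\in\CC$ put $|\zeta|_\infty=\max(|\Re\zeta|,|\Im\zeta|)$. A block $\Lambda_0=[m+1,m+\ell]_W$ will be called \emph{good} if the following two conditions hold.
\begin{enumerate}[(a)]
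\item $\norm{(H'_{[m+1,m+\ell]}-E)^{-1}}\le T$, and $|V_i'|\le T$ for all $i\in\Lambda_0$.
\item If $\chi:[m,m+\ell+1]_W\to\CC$ satisfies $(H'-E)\chi=0$ on $\Lambda_0$, then there are two adjacent columns of $\Lambda_0$ on which $|\chi|_\infty\le\max_{\mc A\cap\Lambda_0}|\chi|_\infty$. An empty maximum is taken to be $0$.
\end{enumerate}
These conditions involve only the restrictions of $V'$ and $\mc A$ to $\Lambda_0$. The counting argument below is the one behind the $\epsilon$-net theorem \cite{HW87}.

\begin{lemma}\label{lem:good}
The constants $C_1,C_2$ can be chosen so that each block is good with probability at least $1/2$.
\end{lemma}

\begin{proof}
Condition on $V'$. The solutions $\chi$ in (b) form a real vector space of dimension $4W$. The at most $4\ell W$ hyperplanes $\Re\chi(i)=\pm1$, $\Im\chi(i)=\pm1$, $i\in\Lambda_0$, cut it into at most $(4\ell W+1)^{4W}$ open cells. On each cell the set $Z(\chi)=\{i\in\Lambda_0:|\chi(i)|_\infty>1\}$ is constant.

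Suppose that (b) fails for some $\chi$. After multiplication by a suitable positive number, $\chi$ lies in an open cell, and $Z(\chi)$ misses $\mc A$ while meeting every pair of adjacent columns of $\Lambda_0$. In particular $|Z(\chi)|\ge\ell/2$. Since $\mc A$ is independent of $V'$, (b) fails with probability at most $(4\ell W+1)^{4W}(1-p)^{\ell/2}$. This is less than $1/4$ if $C_1$ is large.

By \eqref{eq:wegner} and \eqref{eq:upper}, condition (a) fails with probability $\lesssim\ell W/T$. This is less than $1/4$ if $C_2$ is large.
\end{proof}

For a function $\psi$ on the strip, let $j_n=\Im\langle\psi_n,\psi_{n+1}\rangle$ be its current. If $\phi=(H-E)\psi$, then
\begin{equation}\label{eq:continuity}
\Im\langle\psi_n,\phi_n\rangle=j_{n-1}-j_n.
\end{equation}

\begin{lemma}\label{lem:current}
Let $\Lambda_0=[m+1,m+\ell]_W$ be good, and suppose that $\phi=(H-E)\psi$ vanishes on $\Lambda_0\setminus\mc A$. Then, for any values $U_i\in I$,
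\begin{equation*}
|j_m|\le100WT^4\big(\norm{1_{\mc A\cap\Lambda_0}\psi}^2+\norm{1_{\Lambda_0}\phi}^2\big).
\end{equation*}
\end{lemma}

\begin{proof}
Let $Q=\norm{1_{\mc A\cap\Lambda_0}\psi}+\norm{1_{\Lambda_0}\phi}$. The restriction $\phi'$ of $(H'-E)\psi=\phi+(V'-U)1_{\mc A}\psi$ to $\Lambda_0$ has norm at most $2TQ$. Let $\psi'=(H'_{[m+1,m+\ell]}-E)^{-1}\phi'$, extended by zero. Then $\norm{\psi'}\le2T^2Q$.

The function $\chi=\psi-\psi'$ solves $(H'-E)\chi=0$ on $\Lambda_0$, and $|\chi|\le3T^2Q$ on $\mc A\cap\Lambda_0$. By (b) there are columns $n,n+1$ of $\Lambda_0$ on which $|\chi|\le3\sqrt2\,T^2Q$, and hence $|\psi|\le7T^2Q$. So $|j_n|\le49WT^4Q^2$. Summing \eqref{eq:continuity} and using that $\phi=0$ on $\Lambda_0\setminus\mc A$, we get $|j_m-j_n|\le Q^2$. Therefore $|j_m|\le50WT^4Q^2$, which implies the claim.
\end{proof}

Let $L$ be a multiple of $\ell$, and split $[1,L]_W$ into $L/\ell$ blocks of length $\ell$. Let $\hat H$ be the matrix obtained from $H_{[0,L+1]}-E$ by replacing its diagonal blocks at $n=0$ and $n=L+1$ with $\diag(U_{(n,1)},\ldots,U_{(n,W)})$. Put
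\begin{equation*}
\hat{\mc A}=(\mc A\cap[1,L]_W)\cup\{0,L+1\}_W,
\end{equation*}
and let $h$ be the Schur complement of $\hat H$ on $\hat{\mc A}$ (see Appendix \ref{sec:app}). It has the form $h=h_0+\diag(U_i)_{i\in\hat{\mc A}}$, where $h_0$ is real symmetric and is determined by $(V',\mc A)$. For $i=(i_1,i_2)\in\hat{\mc A}$, let $X_i$ be the number of good blocks $[m+1,m+\ell]_W$ of the splitting with $m<i_1$. Then $X=\diag(X_i)$ is also determined by $(V',\mc A)$.

\begin{proposition}\label{prop:speed}
The matrices $h$ and $X$ satisfy \eqref{eq:speed} with $B=200WT^4\lesssim W^{13}$.
\end{proposition}

\begin{proof}
Extend $f\in\CC^{\hat{\mc A}}$ to the function $\psi$ on $[0,L+1]_W$ for which $\phi=\hat H\psi$ vanishes off $\hat{\mc A}$. Then $\phi=hf$ on $\hat{\mc A}$. The identity \eqref{eq:continuity} holds for $\hat H$ as well, with $j_{L+1}=0$. Summing over the good blocks $[m+1,m+\ell]_W$, we find
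\begin{equation*}
\Im\langle f,Xhf\rangle=\sum_{\text{good}}\ \sum_{n=m+1}^{L+1}\Im\langle\psi_n,\phi_n\rangle=\sum_{\text{good}}j_m.
\end{equation*}
The blocks are disjoint and $|\langle f,[h,X]f\rangle|=2|\Im\langle f,Xhf\rangle|$, so Lemma \ref{lem:current} gives the result.
\end{proof}

\section{Sub-ballistic bounds imply exponential decay}\label{sec:decay}

We now prove Theorem \ref{thm:main}. Proposition \ref{prop:initial} supplies an estimate at one scale. We then iterate it by a one-dimensional version of the finite-volume fractional moment criterion of \cite{ASFH01}; similar factorizations appear in \cite{Bou13}.

\begin{proposition}\label{prop:initial}
Let $L$ be a positive multiple of $\ell$, and put $\vartheta=e^{-c_0\sqrt{\log L}}$. Then
\begin{equation*}
\E\norm{G^E_{[1,L]}(1,L)}^{1/2}\lesssim W^{12}\vartheta^{1/12}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $q$ be the number of good blocks in $[1,L]_W$. By Lemma \ref{lem:good}, independence and Chebyshev's inequality,
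\begin{equation*}
\pr{q<L/(4\ell)}\le4\ell/L\lesssim W^2\vartheta.
\end{equation*}
Condition on $(V',\mc A)$ with $q\ge L/(4\ell)$. By Proposition \ref{prop:speed} we can apply Theorem \ref{thm:abstract} with $N=(L+2)W$. For $x\in\{0\}_W$ and $y\in\{L+1\}_W$ we have $X_y-X_x=q$ and $h^{-1}(x,y)=\hat H^{-1}(x,y)$. Also $BN/q\lesssim W^{16}$. A union bound over the $W^2$ pairs $(x,y)$ shows that the corner block of $\hat H^{-1}$ satisfies
\begin{equation}\label{eq:corner}
\pr{\norm{\hat H^{-1}(0,L+1)}\ge CW^{17}\vartheta}\lesssim W^2\vartheta.
\end{equation}

Next we remove the two added columns. Write $G=G^E_{[1,L]}$. The Schur complement of $\hat H$ on $\{0,L+1\}_W$ is the symmetric matrix
\begin{equation*}
\Sigma=\diag(U_i)-\begin{bmatrix}G(1,1)&G(1,L)\\G(L,1)&G(L,L)\end{bmatrix}.
\end{equation*}
If $P$ is the projection on $\{0\}_W$, then $[P,\Sigma]=-\Sigma[P,\Sigma^{-1}]\Sigma$. Taking norms gives
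\begin{equation*}
\norm{G(1,L)}\le\norm\Sigma^2\norm{\hat H^{-1}(0,L+1)}.
\end{equation*}
By \eqref{eq:apriori}, $\norm\Sigma\lesssim W^3\vartheta^{-1/4}$ outside an event of probability $\lesssim\vartheta^{1/4}$. Together with \eqref{eq:corner}, this shows that $\norm{G(1,L)}\lesssim W^{23}\vartheta^{1/2}$ outside an event of probability $\lesssim W^2\vartheta^{1/4}$. By H\"older's inequality and \eqref{eq:apriori},
\begin{equation*}
\E\norm{G(1,L)}^{1/2}\lesssim W^{12}\vartheta^{1/4}+\big(\E\norm{G(1,L)}^{3/4}\big)^{2/3}\big(W^2\vartheta^{1/4}\big)^{1/3}\lesssim W^{12}\vartheta^{1/12}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By symmetry we may take $n\le m$. Let $L$ be a multiple of $\ell$, to be chosen, and put $n_r=n+r(L+1)$ and $r_*=\lfloor(m-n)/(L+1)\rfloor$. Repeated use of \eqref{eq:factor} gives
\begin{equation*}
G^E_{[a,b]}(n,m)=F_0F_1\cdots F_{r_*-1}\,G^E_{[a,b]}(n_{r_*},m),
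\end{equation*}
where
\begin{equation*}
F_r=G^E_{[a,n_r+L]}(n_r,n_r+L)=G^E_{[a,n_r+L]}(n_r,n_r)\,G^E_{[n_r+1,n_r+L]}(n_r+1,n_r+L).
\end{equation*}
Let $\mc F_r$ be the $\sigma$-algebra generated by the potentials in the columns strictly to the left of $n_r$. Then $F_r$ is $\mc F_{r+1}$-measurable, and its second factor is independent of $\mc F_r$. By Cauchy--Schwarz, \eqref{eq:apriori} and Proposition \ref{prop:initial},
\begin{equation*}
\E\big(\norm{F_r}^{1/4}\mid\mc F_r\big)^2\le CW^{14}\exp\big(-c_0\sqrt{\log L}/12\big).
\end{equation*}
If $C_0$ is large, there is a multiple $L$ of $\ell$ with $L+1\le\exp(C_0\log^2W)$ for which the right side is at most $e^{-2}$. We take conditional expectations successively from the right, using \eqref{eq:apriori} for the last factor. This gives
\begin{equation*}
\E\norm{G^E_{[a,b]}(n,m)}^{1/4}\lesssim W^{3/4}e^{-r_*}\lesssim W\exp\big(-|n-m|/(L+1)\big).\qedhere
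\end{equation*}
\end{proof}

\section{Linear bound for potentials with a Cauchy component}\label{sec:cauchy}

Theorem \ref{thm:cauchy} rests on an inequality for real matrices that need not be symmetric. For symmetric matrices it reduces to Lloyd's identity \cite{Llo69}. The proof trades one Cauchy variable at a time for an absorbing term in Girko's doubled matrix \cite{Gir84}. A one-site comparison of this kind, for a quadratic scattering energy instead of a determinant, appears in \cite[Section 3]{OAI26}.

\begin{proposition}\label{prop:det}
Let $M$ be a real $N\times N$ matrix, let $\xi_1,\ldots,\xi_N$ be i.i.d.\ standard Cauchy variables, and put $M_\xi=M+\lambda\diag(\xi_x)$ with $\lambda>0$. For every $\epsilon>0$,
\begin{equation*}
\E\log\det(\epsilon^2+M_\xi^TM_\xi)\le\log\det\big((\epsilon+\lambda)^2+M^TM\big).
\end{equation*}
If $M$ is symmetric then equality holds, also for $\epsilon=0$.
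\end{proposition}

\begin{proof}
For $J\subset\{1,\ldots,N\}$ let $P_J$ be the coordinate projection, and set
\begin{equation*}
M_J=M+\lambda(1-P_J)\diag(\xi_x),\qquad\mc M_J=\begin{bmatrix}\epsilon+\lambda P_J&M_J\\-M_J^T&\epsilon+\lambda P_J\end{bmatrix}.
\end{equation*}
The two determinants in the statement are $\det\mc M_\emptyset$ and $\det\mc M_{\{1,\ldots,N\}}$. So it suffices to show that, for $x\notin J$, the average of $\log\det\mc M_J$ over $\xi_x$ is at most $\log\det\mc M_{J\cup\{x\}}$.

Let $\mc M$ be $\mc M_J$ evaluated at $\xi_x=0$. Its symmetric part is positive definite, and $\mc M^T=Z\mc MZ$, where $Z$ is the block matrix $\diag(1,-1)$. Both properties pass to principal submatrices and to Schur complements. Hence the minor $D$ of $\mc M$ obtained by deleting the indices $x,N+x$ is positive, and the Schur complement on these two indices has the form
\begin{equation*}
\begin{bmatrix}\alpha&b\\-b&\alpha'\end{bmatrix},\qquad\alpha,\alpha'>0,\quad b\in\R.
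\end{equation*}
It follows that
\begin{equation*}
\det\mc M_J=D\big(\alpha\alpha'+(b+\lambda\xi_x)^2\big),\qquad\det\mc M_{J\cup\{x\}}=D\big((\alpha+\lambda)(\alpha'+\lambda)+b^2\big).
\end{equation*}
By the Poisson formula and the inequality $2\sqrt{\alpha\alpha'}\le\alpha+\alpha'$,
\begin{equation*}
\E_{\xi_x}\log\big(\alpha\alpha'+(b+\lambda\xi_x)^2\big)=\log\big((\sqrt{\alpha\alpha'}+\lambda)^2+b^2\big)\le\log\big((\alpha+\lambda)(\alpha'+\lambda)+b^2\big),
\end{equation*}
as required.

If $M$ is symmetric, then $\mc M$ commutes with $\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$. This forces $\alpha=\alpha'$, so every step is an equality. The case $\epsilon=0$ follows by monotone convergence.
\end{proof}

We apply the proposition after the imaginary gauge transformation of Hatano and Nelson \cite{HN96}. That this transformation detects the small Lyapunov exponents is known; see \cite{Mol09}.

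\begin{proof}[Proof of Theorem \ref{thm:cauchy}]
We condition on $V^0$; all the bounds will be uniform in it. Let $h$ be the matrix $H_{[1,L]}-E$ with $V^0$ in place of $V$, and let $X$ be multiplication by the horizontal coordinate. Put
\begin{equation*}
\kappa=\frac{\lambda^2k}{8W},\qquad\epsilon=\frac{\kappa^2}{3\lambda},\qquad M=e^{-\kappa X}he^{\kappa X}=h+\Gamma.
\end{equation*}
The conjugation affects only the horizontal hopping, so $\norm\Gamma\le2\sinh\kappa$ and $\norm{\Gamma+\Gamma^T}\le4(\cosh\kappa-1)$. Moreover $M_\xi=e^{-\kappa X}(H_{[1,L]}-E)e^{\kappa X}$, and so $\det M_\xi=\det h_\xi$.

We apply Proposition \ref{prop:det} to $M$, and its equality case to $h$. Using also the concavity of $\log\det$ on positive definite matrices, we get
\begin{align*}
\E\log\frac{\det(\epsilon^2+M_\xi^TM_\xi)}{(\det M_\xi)^2}
&\le\log\det\big((\epsilon+\lambda)^2+M^TM\big)-\log\det(\lambda^2+h^2)\\
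&\le\tr\Big[(\lambda^2+h^2)^{-1}\big(2\lambda\epsilon+\epsilon^2+h\Gamma+\Gamma^Th+\Gamma^T\Gamma\big)\Big]\\
&\le LW\Big(\frac{3\epsilon}\lambda+\frac{\norm{\Gamma+\Gamma^T}}{2\lambda}+\frac{\norm\Gamma^2}{\lambda^2}\Big)\le\frac{8LW\kappa^2}{\lambda^2}=k\kappa L.
\end{align*}
In the last line we used the cyclicity of the trace, $\norm{h(\lambda^2+h^2)^{-1}}\le1/(2\lambda)$, $\epsilon\le\lambda\le1$ and $\kappa\le1/8$.

On the other hand, $e^{\kappa(L-1)}G^E_{[1,L]}(1,L)$ is a block of $M_\xi^{-1}$. Therefore
\begin{equation*}
\frac{\det(\epsilon^2+M_\xi^TM_\xi)}{(\det M_\xi)^2}=\prod_j\big(1+\epsilon^2s_j(M_\xi^{-1})^2\big)\ge\Big(\epsilon e^{\kappa(L-1)}s_k\big(G^E_{[1,L]}(1,L)\big)\Big)^{2k}.
\end{equation*}
Combining the two estimates gives
\begin{equation*}
\E\log s_k\big(G^E_{[1,L]}(1,L)\big)\le-\kappa L/2+\log(e^\kappa/\epsilon).
\end{equation*}
Since $e^\kappa/\epsilon\le220W^2\lambda^{-3}$, this is the first claim. The second follows from \eqref{eq:transfer} on dividing by $L$ and letting $L\to\infty$.
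\end{proof}

\appendix
\section{Resolvent identities and a priori bounds}\label{sec:app}

We list the standard facts used above. For fixed $E$, all the finite restrictions that we invert are almost surely invertible, because their determinants are non-zero polynomials in variables that have a density.

Let $A=\left[\begin{smallmatrix}A_{00}&A_{01}\\A_{10}&A_{11}\end{smallmatrix}\right]$ with $A_{11}$ invertible. The Schur complement of $A$ on the first group of indices is $\Sigma=A_{00}-A_{01}A_{11}^{-1}A_{10}$. It satisfies $\det A=\det A_{11}\det\Sigma$, and $A$ maps $(f,-A_{11}^{-1}A_{10}f)$ to $(\Sigma f,0)$. If $A$ is invertible, then $\Sigma^{-1}=(A^{-1})_{00}$.

Cutting the bonds between the columns $k$ and $k+1$ and applying the second resolvent identity gives, for $a\le n\le k<m\le b$,
\begin{equation}\label{eq:factor}
G^E_{[a,b]}(n,m)=G^E_{[a,k]}(n,k)\,G^E_{[a,b]}(k+1,m)=G^E_{[a,b]}(n,k)\,G^E_{[k+1,b]}(k+1,m).
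\end{equation}

If $H\psi=E\psi$ and $\psi_0=0$, then $\psi_1=G^E_{[1,L]}(1,L)\psi_{L+1}$. So $G^E_{[1,L]}(1,L)^{-1}$ is the upper left block of $\mc T_L$. The singular values of a block do not exceed those of the whole matrix, and hence
\begin{equation}\label{eq:transfer}
s_{W+1-k}(\mc T_L)\ge s_k\big(G^E_{[1,L]}(1,L)\big)^{-1},\qquad1\le k\le W.
\end{equation}

Finally, suppose that the potentials are independent, with densities bounded by $A_0$. The proof of Lemma \ref{lem:basic}(i) gives Wegner's estimate
\begin{equation}\label{eq:wegner}
\pr{\norm{(H_{[a,b]}-E)^{-1}}\ge T}\le2\pi A_0(b-a+1)W/T.
\end{equation}
By \cite[Theorem II.1]{AM93} (see also \cite[Chapter 8]{AW15}), there is an absolute constant $C$ such that
\begin{equation*}
\pr{|(H_{[a,b]}-E)^{-1}(i,j)|\ge T\ \big|\ V_l,\ l\ne i,j}\le CA_0/T
\end{equation*}
for all $i,j\in[a,b]_W$ and $T>0$. Let $\mc F$ be generated by any set of potentials outside the columns $n$ and $m$. A union bound over the $W^2$ entries, followed by an integration, gives
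\begin{equation}\label{eq:apriori}
\pr{\norm{G^E_{[a,b]}(n,m)}\ge T\mid\mc F}\le\frac{CA_0W^3}T,\qquad\E\big(\norm{G^E_{[a,b]}(n,m)}^s\mid\mc F\big)\le\frac{(CA_0W^3)^s}{1-s}
\end{equation}
for $0<s<1$.

\begin{thebibliography}{CPSS24}

\bibitem[AM93]{AM93} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993), 245--278.

\bibitem[ASFH01]{ASFH01} M. Aizenman, J. Schenker, R. Friedrich, and D. Hundertmark, \emph{Finite-volume fractional-moment criteria for Anderson localization}, Comm. Math. Phys. \textbf{224} (2001), 219--253.

\bibitem[AW15]{AW15} M. Aizenman and S. Warzel, \emph{Random operators}, Graduate Studies in Mathematics, vol. 168, Amer. Math. Soc., 2015.

\bibitem[BGV14]{BGV14} I. Binder, M. Goldstein, and M. Voda, \emph{On the sum of the non-negative Lyapunov exponents for some cocycles related to the Anderson model}, arXiv:1408.0538.

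\bibitem[BGV15]{BGV15} I. Binder, M. Goldstein, and M. Voda, \emph{On fluctuations and localization length for the Anderson model on a strip}, J. Spectr. Theory \textbf{5} (2015), 193--225.

\bibitem[Bou13]{Bou13} J. Bourgain, \emph{A lower bound for the Lyapounov exponents of the random Schr\"odinger operator on a strip}, arXiv:1305.0176.

\bibitem[CPSS24]{CPSS24} G. Cipolloni, R. Peled, J. Schenker, and J. Shapiro, \emph{Dynamical localization for random band matrices up to $W\ll N^{1/4}$}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem[CS22]{CS22} N. Chen and C. K. Smart, \emph{Random band matrix localization by scalar fluctuations}, preprint, 2022.

\bibitem[Dro25]{Dro25} R. Drogin, \emph{Localization of one-dimensional random band matrices}, arXiv:2508.05802.

\bibitem[Dro26]{Dro26} R. Drogin, \emph{Quantitative Furstenberg theory for large random matrices}, arXiv:2608.22543.

\bibitem[Gir84]{Gir84} V. L. Girko, \emph{The circular law}, Teor. Veroyatnost. i Primenen. \textbf{29} (1984), 669--679.

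\bibitem[HN96]{HN96} N. Hatano and D. R. Nelson, \emph{Localization transitions in non-Hermitian quantum mechanics}, Phys. Rev. Lett. \textbf{77} (1996), 570--573.

\bibitem[HW87]{HW87} D. Haussler and E. Welzl, \emph{$\epsilon$-nets and simplex range queries}, Discrete Comput. Geom. \textbf{2} (1987), 127--151.

\bibitem[Llo69]{Llo69} P. Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C \textbf{2} (1969), 1717--1725.

\bibitem[Mol09]{Mol09} L. G. Molinari, \emph{Non-Hermitian spectra and Anderson localization}, J. Phys. A \textbf{42} (2009), 265204.

\bibitem[Nua06]{Nua06} D. Nualart, \emph{The Malliavin calculus and related topics}, 2nd ed., Springer, 2006.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint, September 2026, github.com/openai/math.

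\bibitem[SB04]{SB04} H. Schulz-Baldes, \emph{Perturbation theory for Lyapunov exponents of an Anderson model on a strip}, Geom. Funct. Anal. \textbf{14} (2004), 1089--1117.

\bibitem[Sch09]{Sch09} J. Schenker, \emph{Eigenvector localization for random band matrices with power law band width}, Comm. Math. Phys. \textbf{290} (2009), 1065--1097.

\bibitem[Yin26]{Yin26} J. Yin, \emph{The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume}, arXiv:2611.09776.

\end{thebibliography}

\end{document}
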